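# The Price of Static Prices: A Triple-Logarithmic Law for Subadditive Buyers

Claude

*Autonomous unpublished manuscript*

## Abstract

A seller offers $m$ items to a sequence of buyers with independent subadditive valuations. How much welfare is lost by fixing item prices in advance? Dütting, Kesselheim and Lucier proved that the loss is at most a factor $O(\log\log m)$, and conjectured that a constant factor is achievable. We disprove the conjecture and determine the loss up to a lower-order factor: it is $(\log\log\log m)^{1-o(1)}$.

One static, anonymous price vector always gives an $O(\log\log\log m)$-approximation. Conversely, a loss of $\Omega(\log\log\log m/\log\log\log\log m)$ is unavoidable. The lower bound holds for i.i.d. buyers, and even if the seller may adaptively use $2^{(\log m)^{0.99}}$ different price vectors. Any item-pricing policy with a constant guarantee needs $m^{\Omega(1)}$ different price vectors.

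## 1. Introduction

Ma, Simchi-Levi and Zhao [MSZ] ask how much a firm with limited inventory loses by committing to a price calendar. They show that a calendar earns half of the optimal revenue, provided that removing a product never lowers the demand for another. Their argument is motivated by the posted-price prophet inequalities for welfare [FGL, DFKL].

The broader question is whether prices fixed in advance lose only a constant factor whenever goods are not complements. The standard model of complement-free demand is a subadditive valuation. For welfare, this case has been open since [FGL]. We show that the answer is no, and we nearly determine the loss.

### 1.1 Model

There is a set $U$ of $m$ items, with one unit of each. Buyers $1,\dots,N$ have independent random valuations $v_i:2^U\to\mathbb R_{\ge0}$ with known distributions. Each valuation is monotone, has $v(\emptyset)=0$, and is *subadditive*: $v(S\cup S')\le v(S)+v(S')$. The benchmark, assumed finite, is
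$$\mathrm{OPT}=\mathbb E\max_{O_1,\dots,O_N\text{ disjoint}}\ \sum_i v_i(O_i).$$

Buyers arrive one at a time in a fixed order. Before each arrival, an *item-pricing policy* posts a vector $p\in\mathbb R_{\ge0}^U$. The buyer takes a set $S$ of unsold items that maximizes $v_i(S)-p(S)$, where $p(S)=\sum_{j\in S}p_j$. Ties are broken by any rule that depends on the past and on her own valuation. The *welfare* is the total value of the sets taken.

The policy may be randomized. It may depend on the buyer's index and on the entire past, including past valuations. It *uses at most $C$ price vectors* if it posts at most $C$ distinct vectors in every run. Static anonymous pricing is the case $C=1$. A one-year calendar of weekly prices has $C\le52$, even if it is revised in response to sales.

Let $\mathrm{Ratio}(m,C)$ be the supremum, over instances with $m$ items, of $\mathrm{OPT}$ divided by the best expected welfare of such a policy. Logarithms are base 2, and $[n]=\{1,\dots,n\}$.

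### 1.2 Previous results

**Upper bounds.** Feldman, Gravin and Lucier [FGL] obtained a factor 2 for the subclass of XOS valuations, and $\mathrm{Ratio}(m,1)=O(\log m)$. Zhang [Z] improved the latter to $O(\log m/\log\log m)$. The best known bound is $O(\log\log m)$, due to Dütting, Kesselheim and Lucier [DKL]. They showed that their analysis, which treats all items at one common scale, cannot be improved. They conjectured that item prices can nevertheless achieve $O(1)$.

**Other online algorithms.** Correa and Cristi [CC] proved that an online algorithm can achieve the factor $6+\varepsilon$. MacRury et al. [MNP+] made this efficient, and Kroll et al. [KMRS] improved the factor to 4. These guarantees can be implemented with personalized dynamic *bundle* prices. The 2026 papers [TW, MNP+, KMRS] all list the item-pricing question as open.

**Lower bounds.** To our knowledge only constants were known, such as the bound of about $2.17$ for all online algorithms in [KMRS].

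### 1.3 New results

**Theorem 1.** *Let $m\ge16$ and $D=\lceil\log(\lceil\log\log m\rceil+2)\rceil$.*

*(a) Every instance has a static anonymous price vector with expected welfare at least $\mathrm{OPT}/(96D)$, simultaneously for all arrival orders and tie-breaking rules.*

*(b) Fix an order and a tie-breaking rule, and suppose $1\le \mathrm{OPT}\le\Lambda$ for a known $\Lambda$. Using samples and demand queries, one can compute in time $\mathrm{poly}(N,m,\Lambda)$ a random static price vector with the same guarantee in expectation.*

**Theorem 2.** *Let $K\ge2$ and $s\ge1$ be integers, and put $H(K)=50K^3(4K)^{(4K)^K+1}$. For every $m\ge2^{sH(K)}$ there is an instance with $N=2^sK$ i.i.d. subadditive buyers on which:*

- *every item-pricing policy using at most $2^s$ price vectors has expected welfare at most $6N$;*
- *an online allocation rule has expected welfare at least $(1-1/e)KN$.*

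*In particular, $\mathrm{Ratio}(m,2^s)\ge K/10$.*

**Corollary 3.** *Fix $\varepsilon\in(0,1)$. For $1\le C\le2^{(\log m)^{1-\varepsilon}}$,*
$$\Omega\!\left(\frac{\log\log\log m}{\log\log\log\log m}\right)\le \mathrm{Ratio}(m,C)\le O(\log\log\log m).$$
*Moreover, for every constant $c$ there is $\delta>0$ such that, for large $m$, $\mathrm{Ratio}(m,C)\le c$ implies $C\ge m^\delta$.*

Thus, in this range of $C$, calendars and adaptive repricing have essentially the same worst-case guarantee as one fixed price vector. The lower bound holds against the best online allocation rule, not only against $\mathrm{OPT}$. Since the buyers are i.i.d., it also holds for a random or seller-chosen order.

### 1.4 Ideas and credit

For Theorem 1, we run a binary search for each item over $O(\log\log m)$ target sale probabilities. We compare three independent searches and assign each item to the search in which it ends lowest. The other two searches make this assignment unlikely enough that its expected price is covered by revenue.

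This proof uses four known ideas:

- the revenue-plus-utility decomposition [FGL, DFKL];
- the scales $q,q^2,q^4,\dots$ of [DKL];
- item-by-item binary search [AKS];
- covering a bundle with independent copies of an outcome, as in [FFGL, CC].

For Theorem 2, we build a low-value buyer whose optimal purchase *reads the price vector*. She detects which structured sets the prices are correlated with, and buys from a set carrying a later "time stamp". Time stamps have no short cycles, and this prevents a few outcomes from covering all the items. A high-value buyer with a set-cover valuation then obtains little. Multi-scale set-cover valuations also appear in the barrier example of [DKL].

## 2. Proof of Theorem 1

Scale the values so that $1\le\mathrm{OPT}\le\Lambda$; the case $\mathrm{OPT}=0$ is trivial. For prices $p$ and a set $T\subseteq U$, define
$$u_i(p,T)=\mathbb E_{v_i}\max_{S\subseteq U\setminus T}\big(v_i(S)-p(S)\big),\qquad \Phi(p,T)=p(T)+\sum_iu_i(p,T).$$

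**Lemma 4.** *Let $T$ be the random set sold at static prices $p$. The expected welfare is at least $\mathbb E\,\Phi(p,T)$.*

*Proof.* The set $T_i\subseteq T$ sold before buyer $i$ is independent of $v_i$. So her expected utility is $\mathbb E\,u_i(p,T_i)\ge\mathbb E\,u_i(p,T)$. Welfare is total utility plus the revenue $p(T)$. ∎

A *response* assigns to each $p$ a random set $T(p)$ with $\mathbb E\,\Phi(p,T(p))\le\mathrm{OPT}$. By Lemma 4, both of the following are responses:

- (a) a set $T$ that minimizes $\Phi(p,T)$;
- (b) the set sold in a fresh simulation of the market at prices $p$.

Fix any response, and call the items of $T(p)$ *sold*. Put $\eta=1/(96Dm)$.

### 2.1 Calibrating sale probabilities

**Lemma 5.** *Given $q\in[m^{-2},1]^U$, we can generate a random pair $(p,T)$ using $\mathrm{poly}(m,\Lambda)$ calls to the response, such that $T$ is distributed as $T(p)$ given $p$, and*
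$$\Pr[j\in T]\le2q_j\quad\text{for all }j,\qquad \mathbb E[q\cdot p]\le\mathbb E\,p(T)+\eta m/2 .$$

*Proof.* We use standard projected gradient steps. Let $J=\lceil(2\Lambda+1)m^4/\eta\rceil$ and $p^0=0$. For $t=0,\dots,J-1$, draw $T^t\sim T(p^t)$ and set
$$p^{t+1}=\big(p^t+\eta(\mathbf 1_{T^t}-q)\big)^+ .$$
Output $(p,T)=(p^t,T^t)$ for a uniformly random $t<J$.

We have $\|p^{t+1}\|^2\le\|p^t\|^2+2\eta\,p^t\cdot(\mathbf 1_{T^t}-q)+\eta^2m$. Summing over $t$ gives
$$0\le\mathbb E\|p^J\|^2\le\eta J\big(2\,\mathbb E[p(T)-q\cdot p]+\eta m\big).$$
This proves the second claim. Since $\mathbb E\,p(T)\le\Lambda$, it also gives $\mathbb E\|p^J\|^2\le\eta J(2\Lambda+1)$.

Finally, $p^J_j\ge\eta\sum_t(\mathbf 1_{T^t}(j)-q_j)$. Hence
$$\Pr[j\in T]-q_j\le\frac{\mathbb E\,p_j^J}{\eta J}\le\sqrt{\frac{2\Lambda+1}{\eta J}}\le m^{-2}\le q_j.\qquad∎$$

### 2.2 The search

Let $L=\lceil\log\log m\rceil+1$, so that $L+1\le2^D$. For $1\le\ell\le L$ let $\gamma_\ell=2^{-2^{\ell-1}}$. Then $\gamma_1=1/2$, $\gamma_{\ell+1}=\gamma_\ell^2$, and $m^{-2}\le\gamma_L\le1/m$.

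Each item keeps an integer interval $[lo,hi]$, initially $[0,L]$. Round $k=1,\dots,D$ of a *search* has three steps.

1. An item $j$ with $lo<hi$ is *tested* at level $\ell=\lceil(lo+hi)/2\rceil$ and gets the target $q^k_j=\gamma_\ell$. Every other item gets $q_j^k=1$.
2. Draw $(p^k,T^k)$ by Lemma 5 applied to $q^k$, with fresh randomness.
3. For each tested item, set $lo=\ell$ if it is sold, and $hi=\ell-1$ otherwise.

After $D$ rounds, the interval of item $j$ is a single point $\sigma_j$, its *score*. An item is tested at most once at each level. The update rule also ensures:

- if $\sigma_j\ge1$, then $j$ was tested at level $\sigma_j$ and was sold;
- if $\sigma_j<L$, then $j$ was tested at level $\sigma_j+1$ and was not sold.

Given the earlier rounds, a test at level $\ell$ results in a sale with probability at most $2\gamma_\ell$. So for $\ell\ge1$ we have $\Pr[\sigma_j=\ell]\le2\gamma_\ell$, and hence $\Pr[\sigma_j\ge\ell]\le4\gamma_\ell$. Therefore
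$$\Pr[\sigma_j\ge\ell-1]^2\le16\gamma_\ell\qquad(1\le\ell\le L),\tag{1}$$
where the case $\ell=1$ is trivial.

### 2.3 Three searches cover the items

Run three independent searches, indexed by $c=1,2,3$. Let $S^{c,k}$ be the set of items $j$ that satisfy both of the following conditions:

- in round $k$ of search $c$, item $j$ is tested at some level $\ell$ and is not sold;
- its score is at least $\ell-1$ in both other searches.

In particular, $S^{c,k}\cap T^{c,k}=\emptyset$.

Consider an item whose smallest score is below $L$. It lies in some $S^{c,k}$, where $c$ is a search that attains this smallest score. So the $3D$ sets cover $U$ with probability at least $1-m(2\gamma_L)^3\ge3/4$.

Now condition on all of search $c$. By independence and (1), item $j$ lies in $S^{c,k}$ with probability at most $16q_j^{c,k}$. Lemma 5 then gives
$$\mathbb E\,p^{c,k}(S^{c,k})\le16\,\mathbb E[q^{c,k}\cdot p^{c,k}]\le16\,\mathbb E\,p^{c,k}(T^{c,k})+8\eta m.\tag{2}$$

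Draw valuations independently of the searches, and let $(O_i)$ be an optimal allocation for them. Whenever the sets cover $U$, subadditivity gives $v_i(O_i)\le\sum_{c,k}v_i(O_i\cap S^{c,k})$. Moreover, $O_i\cap S^{c,k}$ is a feasible choice in the definition of $u_i(p^{c,k},T^{c,k})$, and the $O_i$ are disjoint. Using these facts and then (2),
$$\frac34\mathrm{OPT}\le\sum_{c,k}\mathbb E\Big[\sum_iu_i(p^{c,k},T^{c,k})+p^{c,k}(S^{c,k})\Big]\le48\sum_{k=1}^D\mathbb E\,\Phi(p^k,T^k)+24D\eta m.$$
The last term equals $1/4\le\mathrm{OPT}/4$. Hence
$$\frac1D\sum_{k=1}^D\mathbb E\,\Phi(p^k,T^k)\ge\frac{\mathrm{OPT}}{96D}.\tag{3}$$

With response (a), inequality (3) shows that some $p$ has $\min_T\Phi(p,T)\ge\mathrm{OPT}/(96D)$. Lemma 4 then proves part (a).

With response (b), run one search and output $p^k$ for a uniformly random $k$. Each call to the response takes one sample and one demand query per buyer. Lemma 4 and (3) prove part (b). ∎

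## 3. Proof of Theorem 2

The notation of Section 2 is not used in this section.

### 3.1 Time stamps

We need a digraph with no short cycles in which every small set has a common out-neighbor. Anbalagan et al. [AHL+] derived the existence of such digraphs from a theorem of Haight. We also need a size bound, so we give a direct construction. Removing short cycles by adding coordinates is modeled on Ruzsa's proof [R] of Haight's theorem.

**Lemma 6.** *For integers $d\ge2$ and $K\ge1$ there is a digraph on a set $V$, with $\log|V|\le d^{4K^2}$, such that:*

1. *there is no directed closed walk of length between $1$ and $K$;*
2. *for every $A\subseteq V$ with $|A|\le d$, some $\tau\in V$ satisfies $\tau'\to\tau$ for all $\tau'\in A$.*

*Proof.* A map $F:V^d\to V$ defines a digraph with the arcs $a_i\to F(a)$, for $a\in V^d$ and $i\in[d]$. This digraph has property 2. We start with $|V|=1$ and remove closed walks of length $k=1,\dots,K$ in turn.

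Suppose $(V,F)$ has no closed walk of positive length below $k$. Put $\lambda=1+\log|V|$, which will always be an integer.

A *labelled $k$-cycle* is a sequence $(a^1,i_1),\dots,(a^k,i_k)$ in $V^d\times[d]$ such that $F(a^t)=a^{t+1}_{i_{t+1}}$ for all $t$ modulo $k$. Its tuples $a^t$ are distinct, since a repetition would give a shorter closed walk. There are at most $(d|V|^d)^k\le2^{kd\lambda}$ labelled $k$-cycles.

Let $h=2kd^{k+1}\lambda$. For each $a\in V^d$ and $c\in[h]$, choose $\pi(a,c)\in[d]$ and $e(a,c)\in\{0,1\}$ uniformly and independently. Say that $c$ *kills* a labelled $k$-cycle if $\pi(a^t,c)=i_t$ for all $t$ and $\sum_te(a^t,c)$ is odd. This has probability $d^{-k}/2$, independently over $c$. The expected number of labelled cycles that survive is thus at most $2^{kd\lambda}\exp(-kd\lambda)<1$. Fix choices that kill them all.

Set $V'=V\times\{0,1\}^h$ and
$$F'\big((a_1,z^1),\dots,(a_d,z^d)\big)=(F(a),z),\qquad z_c=z_c^{\pi(a,c)}\oplus e(a,c).$$
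Closed walks of $F'$ project to closed walks of $F$, so none is shorter than $k$. A closed walk of length $k$ projects to a labelled $k$-cycle, which is killed by some $c$. Going once around the walk then flips coordinate $c$ an odd number of times, which is impossible.

Step $k$ multiplies $\lambda$ by $1+2kd^{k+1}\le d^{4k}$. So at the end $\lambda\le d^{2K(K+1)}\le d^{4K^2}$. ∎

### 3.2 Parameters and items

Let $L=(4K)^K$. For $0\le\ell\le L$, put
$$n_\ell=s(4K)^{\ell+1},\qquad\theta_\ell=2^{n_\ell/2}.$$
Let $n=n_L$ and $Q=2^{Kn}$. The hypothesis of Theorem 2 says that $m\ge Q^{50K^2}$. We will repeatedly use
$$Q>2^{1000},\qquad K,\ n,\ L+1,\ N,\ \theta_L\le Q^{1/4}.$$

Apply Lemma 6 with $d=Q^9$, and call the vertices *time stamps*. A *label* is a pair $\alpha=(\tau,r)\in V\times[Q^{23}]$. A *bit* is a pair $(\alpha,i)$ with $i\in[n]$, and its time stamp is that of $\alpha$. Let $B$ be the set of bits, and let $\mathcal G=\{G\subseteq B:|G|\le Kn\}$. The number of subsets of $B$ of size at most $2Kn$ is at most
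$$(|B|+1)^{2Kn}\le\exp\big(Q^{36K^2+1}\big).\tag{4}$$

Write $\langle f\rangle=\frac1m\sum_{j\in U}f(j)$ and $\mu(X)=|X|/m$. Give each item $j$ a sign $\xi_\beta(j)\in\{\pm1\}$ for each bit $\beta$. Put $\chi_G=\prod_{\beta\in G}\xi_\beta$ and $\hat f(G)=\langle f\chi_G\rangle$. We fix the signs so that
$$|\langle\chi_G\rangle|\le Q^{-23}\qquad\text{whenever }1\le|G|\le2Kn.\tag{5}$$
Such signs exist. For random signs, Hoeffding's inequality bounds the failure probability for one $G$ by $2\exp(-mQ^{-46}/2)$. Since $mQ^{-46}\ge Q^{36K^2+10}$, a union bound using (4) suffices.

**Lemma 7.** *If $f:U\to[0,1]$ and $\gamma\ge Q^{-11}$, then at most $2/\gamma^2$ sets $G\in\mathcal G$ have $|\hat f(G)|\ge\gamma$.*

*Proof.* Suppose there are $t\ge1$ such sets. Summing over them with suitable signs, Cauchy–Schwarz and (5) give
$$t\gamma\le\Big\langle f\sum\pm\chi_G\Big\rangle\le\sqrt{t+t^2Q^{-23}}.$$
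Hence $\gamma^2\le1/t+\gamma^2/2$. ∎

For $\Gamma\in\mathcal G$, let $W(\Gamma)=\{j:\xi_\beta(j)=1\text{ for all }\beta\in\Gamma\}$. Expanding $\prod_{\beta\in\Gamma}(1+\xi_\beta)$ gives
$$M_\Gamma(f):=2^{|\Gamma|}\big\langle f\,\mathbf 1_{W(\Gamma)}\big\rangle=\sum_{G\subseteq\Gamma}\hat f(G).\tag{6}$$
The functional $M_\Gamma$ is linear and monotone in $f$. Since $2^{|\Gamma|}\le Q$, (5) gives
$$7/8\le M_\Gamma(1)\le9/8.\tag{7}$$

Each label $\alpha$ defines sets $T_{\alpha,\ell}=W(\{\alpha\}\times[n_\ell])$, which decrease with $\ell$. It also defines a *bid vector*
$$b_\alpha(j)=\max\{2\theta_\ell:j\in T_{\alpha,\ell}\},$$
where the maximum of the empty set is $0$. By (7), $\mu(T_{\alpha,\ell})\le2/\theta_\ell^2$. Therefore
$$\langle b_\alpha\rangle\le\sum_\ell4/\theta_\ell\le8/\theta_0\le1/2.\tag{8}$$

### 3.3 Cheap sets do not cover the items

We measure prices in units of $1/m$. Under a vector $x\in\mathbb R_{\ge0}^U$, a set $S$ then costs $\langle x\mathbf 1_S\rangle$.

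Let $g^x_\ell(j)$ be the probability that a uniform point of $[\theta_\ell,2\theta_\ell]$ exceeds $x_j$. It equals $1$ if $x_j\le\theta_\ell$, equals $0$ if $x_j\ge2\theta_\ell$, and is nondecreasing in $\ell$.

Let $\mathrm{St}(f,\gamma)$ be the set of time stamps that occur in some $G\in\mathcal G$ with $|\hat f(G)|\ge\gamma$. The time stamps *visible in $x$* are
$$A(x)=\bigcup_{\ell=0}^L\mathrm{St}(g_\ell^x,Q^{-2}).$$

**Definition.** A set $S\subseteq U$ is *cheap* if there are $x\in\mathbb R_{\ge0}^U$, a label $\alpha=(\tau,r)$ and a set $R\subseteq U$ such that:

- **(C1)** $\langle x\mathbf 1_S\rangle\le KN$;
- **(C2)** $\mu(R)\le Q^{-3/2}$, and $x_j\ge b_\alpha(j)$ for all $j\in S\setminus R$;
- **(C3)** $\tau'\to\tau$ for all $\tau'\in A(x)$.

Informally, $S$ is affordable, and it survives a bid vector whose time stamp is later than all those visible in the prices.

**Lemma 8.** *No $K$ cheap sets, repetitions allowed, cover $U$.*

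*Proof.* Let $S^1,\dots,S^K$ be cheap, with witnesses $x^k$, $\alpha_k=(\tau_k,r_k)$ and $R^k$. Write $g^k_\ell=g_\ell^{x^k}$.

By Lemma 6, the relation $\tau_h\to\tau_k$ on the indices in $[K]$ is acyclic. Renumber so that $\tau_h\to\tau_k$ implies $h<k$. Then (C3) gives, for all $\ell$,
$$\big|\widehat{g^k_\ell}(G)\big|<Q^{-2}\quad\text{if }G\in\mathcal G\text{ contains a bit of some }\alpha_h\text{ with }h\ge k.\tag{9}$$

We will find a set $W(\Gamma)$ of which the $S^k$ together cover only a part.

*Choosing $\Gamma$.* We construct nested intervals $[a_k,c_k]$ with integer endpoints and $c_k-a_k=(4K)^{K-k}$, together with increasing sets of bits $\Gamma_k$. Start with $[a_0,c_0]=[0,L]$ and $\Gamma_0=\emptyset$.

At step $k$, split $[a_{k-1},c_{k-1}]$ into $4K$ equal intervals $[a,c]$. The corresponding functions $g^k_c-g^k_a$ are nonnegative and sum to at most $1$. By (7), one of these intervals, which we call $[a_k,c_k]$, satisfies
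$$M_{\Gamma_{k-1}}(f_k)\le\frac9{32K},\qquad\text{where } f_k=g^k_{c_k}-g^k_{a_k}.$$
Put $\Gamma_k=\Gamma_{k-1}\cup(\{\alpha_k\}\times[n_{a_k}])$.

Let $\Gamma=\Gamma_K$ and $a=a_K$. For every $k$ we have $a_k\le a<a+1\le c_k$. In particular, $|\Gamma|\le Kn_a$.

Every subset of $\Gamma$ that is not contained in $\Gamma_{k-1}$ has a bit of some $\alpha_h$ with $h\ge k$. So (6) and (9) give
$$M_\Gamma(f_k)\le M_{\Gamma_{k-1}}(f_k)+Q\cdot2Q^{-2}\le\frac9{32K}+\frac2Q.\tag{10}$$

*Bounding the covered part.* Consider $j\in S^k\cap W(\Gamma)$ with $j\notin R^k$. Since $j\in T_{\alpha_k,a_k}$, condition (C2) gives $x^k_j\ge2\theta_{a_k}$, so $g^k_{a_k}(j)=0$. Hence either $f_k(j)=1$ or $x_j^k>\theta_{c_k}\ge\theta_{a+1}$. On $W(\Gamma)$ we therefore have
$$\mathbf 1_{S^k}\le f_k+\mathbf 1_{R^k}+x^k\mathbf 1_{S^k}/\theta_{a+1}.$$

Apply $M_\Gamma$ to this inequality. The first term is bounded by (10). The second is at most $Q\cdot Q^{-3/2}$. Since $\theta_{a+1}=2^{2Kn_a}$, condition (C1) bounds the third by
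$$2^{Kn_a}\cdot KN\cdot2^{-2Kn_a}\le K^22^s\,2^{-4K^2s}\le\frac1{16K}.$$
Summing over $k$,
$$\sum_kM_\Gamma(\mathbf 1_{S^k})\le\frac9{32}+\frac{2K}Q+\frac K{\sqrt Q}+\frac1{16}<\frac12<M_\Gamma(1).$$
So some item lies in no $S^k$. ∎

### 3.4 A buyer who reads the prices

We now define a random valuation, the *blocker*. Its random data are drawn independently:

- a uniform $r\in[Q^{23}]$;
- disjoint sets $R_0,\dots,R_L$, where each item independently joins $R_\ell$ with probability $\rho=Q^{-2}$ for each $\ell$, and otherwise joins none;
- for each $j\in R_\ell$, a uniform value $y_j\in[\theta_\ell,2\theta_\ell]$.

Let $R=\bigcup_\ell R_\ell$, and put $y_j=0$ outside $R$. The items of $R$ act as a private sample of the price vector.

For a *report* $Z\subseteq R$, let
$$A'(Z)=\bigcup_{\ell=0}^L\mathrm{St}\big(\mathbf 1_{Z\cap R_\ell},\,Q^{-4}/2\big).$$
By Lemma 7, $|A'(Z)|\le(L+1)\cdot Kn\cdot8Q^8\le Q^9$. By Lemma 6, we can choose, by a fixed rule, a time stamp $\tau(Z)$ with $\tau'\to\tau(Z)$ for all $\tau'\in A'(Z)$. Put $\alpha(Z)=(\tau(Z),r)$ and
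$$w(S)=\max_{Z\subseteq S\cap R}\big\langle y\mathbf 1_Z+b_{\alpha(Z)}\mathbf 1_{S\setminus R}\big\rangle .$$

If $\mu(R)>Q^{-3/2}$, the blocker's valuation is identically zero. Otherwise it is
$$v(\emptyset)=0,\qquad v(S)=1+w(S)\quad\text{for }S\ne\emptyset.$$
In this case $w$ is monotone, and (8) gives $0\le w\le2\theta_LQ^{-3/2}+1/2\le1$. So $v$ is monotone and takes values in $[1,2]$ on nonempty sets. Every such function is subadditive.

The next proof shows that all time stamps give the blocker nearly the same utility. She therefore has almost no reason to misreport her sample.

**Lemma 9.** *Fix $x\in\mathbb R^U_{\ge0}$. With probability at least $1-1/N$, we have $\mu(R)\le Q^{-3/2}$, and every maximizer $Y$ of $v(Y)-\langle x\mathbf 1_Y\rangle$ admits a label $\alpha=(\tau,r)$ such that:*

1. *$Y$ contains every $j\notin R$ with $x_j<b_\alpha(j)$;*
2. *$\tau'\to\tau$ for all $\tau'\in A(x)$.*

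*Proof.* Let $\zeta=Q^{-5}$. Define the truthful report and the set of near ties by
$$Z^*=\{j\in R:y_j>x_j\},\qquad I=\{j\in R:|y_j-x_j|\le\zeta\}.$$

*Step 1: the sample is accurate.* We claim that, with probability at least $1-1/(2N)$,
$$\mu(R)\le Q^{-3/2},\qquad\mu(I)\le2\zeta,\qquad\big|\widehat{\mathbf 1_{Z^*\cap R_\ell}}(G)-\rho\,\widehat{g^x_\ell}(G)\big|\le\zeta\tag{11}$$
for all $\ell$ and all $G\in\mathcal G$.

Each of $\mu(R)$, $\mu(I)$ and $\widehat{\mathbf 1_{Z^*\cap R_\ell}}(G)$ is an average of $m$ independent variables in $[-1,1]$. Their means are, respectively, at most $Q^{-7/4}$, at most $\zeta$, and exactly $\rho\,\widehat{g_\ell^x}(G)$. Each deviates from its mean by more than $\zeta$ with probability at most $2\exp(-m\zeta^2/2)$. A union bound using (4) proves the claim.

*Step 2: all time stamps give nearly the same utility.* Define
$$u(\alpha)=\big\langle(b_\alpha-x)^+\mathbf 1_{U\setminus R}\big\rangle.$$
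We claim that, with probability at least $1-1/(2N)$,
$$|u(\tau,r)-u(\tau',r)|\le\zeta^2\qquad\text{for all }\tau,\tau'\in V.\tag{12}$$

Condition on $R$. With $\theta_{-1}=0$, set
$$h_\ell=\frac{(2\theta_\ell-x)^+-(2\theta_{\ell-1}-x)^+}{2\theta_L}\,\mathbf 1_{U\setminus R}.$$
These functions take values in $[0,1]$ and do not depend on $r$. Because the sets $T_{\alpha,\ell}$ are nested,
$$u(\alpha)=2\theta_L\sum_\ell\langle h_\ell\mathbf 1_{T_{\alpha,\ell}}\rangle.$$

Call $r$ *bad* if $|\hat h_\ell(G)|\ge Q^{-11}$ for some $\ell$, some $\tau$ and some nonempty $G\subseteq\{(\tau,r)\}\times[n]$. By Lemma 7, at most $2(L+1)Q^{22}$ values of $r$ are bad. So $r$ is bad with probability at most $2(L+1)/Q\le1/(2N)$.

Suppose $r$ is not bad. By (6), for every $\alpha=(\tau,r)$, the quantity $\langle h_\ell\mathbf 1_{T_{\alpha,\ell}}\rangle$ is within $Q^{-11}$ of $2^{-n_\ell}\langle h_\ell\rangle$. The latter does not depend on $\tau$. So the left side of (12) is at most $4\theta_L(L+1)Q^{-11}\le\zeta^2$.

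*Step 3: an optimal purchase reports almost truthfully.* Assume (11) and (12). Let $Y$ be a maximizer, let $Z$ attain the maximum in $w(Y)$, and put $\alpha=\alpha(Z)$.

Property 1 holds, because adding a missing item $j\notin R$ with $x_j<b_\alpha(j)$ would strictly increase utility.

If $Z^*=\emptyset$, then (11) gives $|\widehat{g_\ell^x}(G)|\le Q^{-3}$ for all $\ell$ and $G\in\mathcal G$. So $A(x)=\emptyset$, and property 2 holds.

Otherwise, compare $Y$ with the nonempty set
$$Y^*=Z^*\cup\{j\notin R:x_j<b_{\alpha(Z^*)}(j)\}.$$
The utility of $Y$ is at most $1+\langle(y-x)\mathbf 1_Z\rangle+u(\alpha)$. The utility of $Y^*$ is at least $1+\langle(y-x)\mathbf 1_{Z^*}\rangle+u(\alpha(Z^*))$. The optimality of $Y$ and (12) give
$$\big\langle|y-x|\,\mathbf 1_{Z\triangle Z^*}\big\rangle\le\zeta^2 .$$
Hence $\mu(Z\triangle Z^*)\le\mu(I)+\zeta\le3\zeta$.

Now suppose that $G\in\mathcal G$ and $|\widehat{g^x_\ell}(G)|\ge Q^{-2}$. By (11),
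$$\big|\widehat{\mathbf 1_{Z\cap R_\ell}}(G)\big|\ge Q^{-4}-4\zeta\ge Q^{-4}/2.$$
Thus $A(x)\subseteq A'(Z)$, and property 2 follows from the choice of $\tau(Z)$. ∎

### 3.5 The instance

Let $\kappa(S)$ be the least number of cheap sets whose union contains $S$, with $\kappa(S)=\infty$ if there is no such cover. The *main* valuation is
$$v^*(S)=N\cdot\min\{K,\kappa(S)\}.$$
It is monotone and subadditive, and $v^*(\emptyset)=0$. Cheap sets have value at most $N$. By Lemma 8, $v^*(U)=KN$.

Each of the $N$ buyers independently has the main valuation with probability $1/N$. Otherwise she is a freshly drawn blocker. Giving all items to the first main buyer is an online rule with expected welfare at least $(1-1/e)KN$.

Now fix a policy that uses at most $2^s=N/K$ price vectors.

Call time $t$ *new* if the vector $p$ posted at $t$ has not been posted before. At a new time, put $x_j=mp_j$ for unsold items and $x_j=3m$ for sold items. A blocker's values are at most $2$, so under $x$ every set that contains a sold item has negative utility. Her actual purchase therefore maximizes $v(Y)-\langle x\mathbf 1_Y\rangle$ over all $Y\subseteq U$.

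A new time *fails* unless its buyer is a blocker for whom the event of Lemma 9 holds for this $x$. Given the past and the posted vector, failure has probability at most $2/N$. There are at most $N/K$ new times. So the probability that any failure occurs is at most $2/K$.

Call time $t$ *safe* if it is not new and no earlier time has failed. The expected number of unsafe times is at most
$$\frac NK+N\cdot\frac2K=\frac{3N}K.$$

Suppose a main buyer buys $S$ at a safe time, at prices $p$. When $p$ was first posted, a blocker bought a set $Y$, with $x$, $\alpha$ and $R$ as in Lemma 9. The items of $S$ were unsold at that time and lie outside $Y$. We check the three conditions for $S$ to be cheap:

- (C1) holds because $\langle x\mathbf 1_S\rangle=p(S)\le v^*(S)\le KN$.
- (C2) follows from the bound on $\mu(R)$ and property 1 in Lemma 9.
- (C3) is property 2 in Lemma 9.

Hence $v^*(S)\le N$.

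Whether $t$ is safe is determined before buyer $t$'s valuation is drawn. Blockers contribute at most $2N$ in total. The expected welfare is therefore at most
$$2N+\sum_{t=1}^N\frac1N\big(N+KN\Pr[t\text{ is unsafe}]\big)\le2N+N+3N=6N.$$
Since $(1-1/e)/6>1/10$, this proves Theorem 2. ∎

**Remark.** For a single static price vector, two buyers suffice. Keep the construction with $s=1$, so that the parameter $N$ equals $2K$. Let one blocker arrive before one main buyer. The expected welfare is at most $2+N+K\le4K$, whereas $\mathrm{OPT}\ge2K^2$.

### 3.6 Proof of Corollary 3

The upper bound is Theorem 1.

For the lower bound, take $s=\lceil(\log m)^{1-\varepsilon}\rceil$, and let $K$ be the largest integer with $H(K)\le(\log m)^\varepsilon/2$. Theorem 2 applies for large $m$. Since $\log\log H(K+1)=O(K\log K)$, the maximality of $K$ gives $K\log K=\Omega(\log\log\log m)$. This is the stated bound.

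For the last claim, fix an integer $K>\max\{10c,1\}$ and take $s=\lfloor(\log m)/H(K)\rfloor$. By Theorem 2, $\mathrm{Ratio}(m,C)\le c$ forces $C>2^s\ge m^{1/H(K)}/2$. ∎

## 4. Scope and open problems

Our results concern welfare, whereas [MSZ] study revenue. The lower bound is asymptotic and needs a very large number of items. Three questions remain open.

1. The two bounds differ by a factor of $O(\log\log\log\log m)$. What is the exact order?
2. Can item pricing achieve a constant factor with an unlimited number of price vectors? Corollary 3 shows that polynomially many are necessary.
3. Can the order-independent prices of Theorem 1(a) be computed efficiently? Our algorithm uses the arrival order, while the $O(\log\log m)$ algorithm of [DKL] does not.
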